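\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Convergence of Markovian spherical averages]{Mean and pointwise convergence of Markovian spherical averages for actions of free and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

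\begin{abstract}
We find necessary and sufficient conditions for the mean convergence, and for the pointwise convergence, of the spherical averages defined by a finite Markov chain with labels in a group. Mean convergence holds exactly when the labels satisfy a relation of nonzero signed length. Pointwise convergence holds exactly when the chain has no drift in the abelianization, and then it holds for all functions in $L\log\log L$. This class is optimal, already for the uniform averages on a free group, where convergence was previously known in $L\log L$. As an application, the uniform spherical averages of any non-elementary hyperbolic group, in any word metric, converge pointwise along the residue classes of a fixed modulus.
\end{abstract}
\maketitle

\section{Introduction}

Let a countable group $\Gamma$ act by measure-preserving transformations on a standard probability space $(X,\mu)$. We write the action on the right.

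Let $G=(V,E)$ be a finite strongly connected directed graph with $E\neq\emptyset$; loops and multiple edges are allowed. An edge $a$ goes from $a^-$ to $a^+$. It carries a label $\cL(a)\in\Gamma$ and a probability $\Pi_a>0$, where $\sum_{a^-=v}\Pi_a=1$ for each vertex $v$. Let $\nu$ be the stationary distribution of this Markov chain and put $J_a=\nu(a^-)\Pi_a$. For a directed path $p=(a_1,\dots,a_n)$ from $p^-$ to $p^+$, set
$$|p|=n,\qquad \cL(p)=\cL(a_1)\cdots\cL(a_n),\qquad \Pi_p=\Pi_{a_1}\cdots\Pi_{a_n}.$$
The \emph{Markovian spherical averages} and their block means are
$$S_nf(x)=\sum_{|p|=n}\nu(p^-)\,\Pi_p\,f(x\cL(p)),\qquad \bar S_{n,k}=\frac1k\sum_{i=0}^{k-1}S_{n+i}.$$
Up to the passage from left to right actions, the averages of Bowen, Bufetov and Romaskevich \cite{BBR} are those for which $\Gamma$ is free and $\cL(a)$ depends only on $a^-$. They proved that $\bar S_{n,2k}$ is mean ergodic when the chain is \emph{admissible of order $k$}, a condition which asks $G$ to contain a certain subgraph. Our aim is to decide exactly when the averages converge, in norm and almost everywhere.

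\begin{defn}
A \emph{walk} in $G$ may traverse edges in either direction. An edge traversed backwards contributes $\cL(a)^{-1}$ to the label of the walk and $-1$ to its \emph{signed length}. The \emph{flow} of a walk is the vector in $\Z^E$ that counts its traversals with signs. The labels of the closed walks at $v$ form a subgroup $\Gamma_v\le\Gamma$. These subgroups are conjugate, and we fix a base vertex $o$.
\end{defn}

\begin{defn}
A \emph{relation} is a closed walk whose label is the identity $e$. The \emph{period} $d\ge0$ is the greatest common divisor of the signed lengths of all relations. The chain is \emph{centered} if $J\in\R^E$ is a real linear combination of flows of relations.
\end{defn}

Put $\Phi(t)=t\log\log(16+t)$, and write $f\in L\log\log L$ when $\int\Phi(|f|)<\infty$.

\begin{thm}\label{thm:main}
Suppose $\Gamma_o=\Gamma$.
\begin{enumerate}
\item There is a $k$ such that $\bar S_{n,k}f$ converges in $L^1$ for every action and every $f\in L^1$ if and only if $d>0$. In that case each sequence $(S_{dn+i}f)_n$ converges in $L^1$, and $\bar S_{n,d}f\to\E[f|\Gamma]$ in $L^1$.
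\item There is a $k$ such that $\bar S_{n,k}f$ converges almost everywhere for every action and every bounded $f$ if and only if the chain is centered. In that case $d>0$, and the sequences in \textup{(1)} converge almost everywhere for every $f\in L\log\log L$.
\end{enumerate}
\end{thm}

Here $\E[f|\Gamma]$ denotes conditional expectation on the $\Gamma$-invariant sets.

\begin{remark}
Part (1) contains the theorem of \cite{BBR}. Admissibility of order $k$ includes the condition $\Gamma_o=\Gamma$, and it forces $d\mid 2k$. Indeed, in the notation of \cite[Definition 1]{BBR}, go from $u$ to $w$ along $p$ and return along $q$; or go from $u$ to $p_1$, once around the cycle $pq^*$, and back to $u$. These closed walks have the same label, and their signed lengths are $0$ and $2k$.
\end{remark}

For a group with a finite symmetric generating set, let $\Sigma_n$ be the sphere of radius $n$ in the word metric, and put $\sigma_nf(x)=|\Sigma_n|^{-1}\sum_{g\in\Sigma_n}f(xg)$. For a free group with its standard generators these are the averages $S_n$ of a centered chain with $d=2$. They show that the class in Theorem \ref{thm:main} cannot be enlarged.

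\begin{thm}\label{thm:sharp}
Let $\F$ be a free group of finite rank at least $2$ with its standard generators. Let $\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\liminf_{t\to\infty}\Psi(t)/\log\log t=0$. Then there are an action of $\F$ and an integrable $f\ge0$ such that $\int f\Psi(f)\,d\mu<\infty$ and $\sup_n\sigma_{2n}f=\infty$ almost everywhere.
\end{thm}

We will show that the chains which code a hyperbolic group are always centered. This gives the following theorem.

\begin{thm}\label{thm:hyp}
Let $\Gamma$ be a non-elementary hyperbolic group with any finite symmetric generating set. There are an integer $d\ge1$, a normal subgroup $\Lambda$ of finite index, and probability measures $\kappa_0,\dots,\kappa_{d-1}$ on $\Gamma/\Lambda$ such that, for every action,
$$\lim_{n\to\infty}\sigma_{dn+i}f(x)=\sum_{g\in\Gamma/\Lambda}\kappa_i(g)\,\E[f|\Lambda](xg)\qquad(0\le i<d).$$
The convergence holds in $L^1$ for $f\in L^1$, and almost everywhere for $f\in L\log\log L$. In particular, if $\Lambda$ acts ergodically, as it does in every weakly mixing action, then $\sigma_nf\to\int f\,d\mu$.
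\end{thm}

Centering can be tested by computing a drift. Choose a walk $t_v$ from $o$ to each $v$, and put $\cL_o(a)=\cL(t_{a^-})\cL(a)\cL(t_{a^+})^{-1}\in\Gamma_o$.

\begin{prop}\label{prop:drift}
The chain is centered if and only if $\sum_aJ_a\,\chi(\cL_o(a))=0$ for every homomorphism $\chi:\Gamma_o\to\Z$. If $\Gamma_o=\Gamma$, one may replace $\cL_o$ by $\cL$. A centered chain has $d>0$.
\end{prop}

\begin{proof}
Flows are integer vectors. So the chain is centered if and only if $J$ is orthogonal to every $c\in\Z^E$ whose signed sum along each relation vanishes. Every $\chi\circ\cL_o$ is such a vector. Conversely, the sum of such a $c$ along a closed walk at $o$ depends only on the label, and so defines a homomorphism $\chi$. Then $c-\chi\circ\cL_o$ is a coboundary $a\mapsto b(a^+)-b(a^-)$. If $\Gamma_o=\Gamma$, so is $c-\chi\circ\cL$. By stationarity, $J$ is orthogonal to coboundaries. Finally, if $d=0$ we may take $c\equiv1$, which is not orthogonal to $J$.
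\end{proof}

\subsection{Historical remarks}

The mean ergodic theorem for spheres in a free group is due to Guivarc'h \cite{Gui}. Pointwise convergence was obtained in $L^2$ by Nevo \cite{Nevo}, in $L^p$ for $p>1$ by Nevo and Stein \cite{NS}, and in $L\log L$ by Bufetov \cite{Buf}, whose theorem covers symmetric Markov chains. These results go back to the theorems of Stein \cite{Stein} and Rota \cite{Rota} on powers of a self-adjoint Markov operator. Tao \cite{Tao} showed that convergence fails in $L^1$ by adapting an example of Ornstein \cite{Orn}. Theorems \ref{thm:main} and \ref{thm:sharp} locate the threshold between these results. Whether the theorem of \cite{BBR} has a pointwise counterpart is left open in \cite[\S1.3]{BKS}; Theorem \ref{thm:main}(2) answers this question.

Bufetov \cite[Conjecture 1]{Buf} conjectured that $\sigma_{2n}f$ converges almost everywhere and in $L^p$ for every hyperbolic group, with a limit invariant under the elements of even length. Bufetov, Klimenko and Series \cite{BKS} proved convergence in $L\log L$ for Fuchsian groups with generators coming from suitable fundamental domains. For general hyperbolic groups there are results for actions on finite sets \cite{Bow}, for Ces\`aro means of the $\sigma_n$ \cite{FN,BKK,PS}, and for averages on spherical shells \cite{BN}. Theorem \ref{thm:hyp} proves the conjecture for non-elementary groups, with two corrections which \S\ref{sec:exhyp} shows to be necessary.

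The role of drift is familiar for independent steps. On $\Z$, a nonzero mean destroys pointwise convergence of convolution powers \cite{BJR}. Centered walks on groups were studied through cycle decompositions by Mathieu \cite{Mat}, and Dungey \cite{Dun} proved time regularity estimates for them. Lemma \ref{lem:sector} is a Markovian version of the sector condition used in that theory. Le Merdy and Xu \cite{LX} proved maximal inequalities for analytic positive contractions of $L^p$, $p>1$.

Near $L^1$, the closest results we know concern the heat semigroup of $\R^n$. Spector and Stockdale \cite{SS} obtained a weak type bound $O(\log n)$ by partial balayage, and still smaller bounds appear in the preprint \cite{Leb}. Our maximal inequality is also potential-theoretic. It rests on the classical passage from a bound on energy to a bound on potential through the maximum principle.

\subsection{Examples}

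\subsubsection{Chains on a free group}
Suppose the labels are free generators or their inverses, and $\Gamma_o=\F$. By Proposition \ref{prop:drift}, pointwise convergence holds exactly when each generator has the same stationary frequency as its inverse. No symmetry of the transition probabilities is needed. On the other hand, take independent steps $a^{\pm1},b^{\pm1}$ with positive probabilities and $\PP(a)\neq\PP(a^{-1})$. This chain is admissible, but pointwise convergence fails for it.

Independent steps $a,a^2,b$ give $d=1$, so $S_nf\to\E[f|\F]$ in $L^1$. This chain is not admissible, since no product of labels is the inverse of another.

\subsubsection{The form of the limit for hyperbolic groups}\label{sec:exhyp}
In $\langle a,b\mid a^2,b^3\rangle$ with generators $a,b^{\pm1}$, each element of $\Sigma_{2n}$ contains the letter $a$ exactly $n$ times. Let $a$ exchange two points, let $b$ fix them, and let $f=\pm1$. Then $\sigma_{2n}f=(-1)^nf$, so one cannot always take $d=2$.

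Next let $\F$ have rank $r$, and let $\F\times\Z/2$, with its standard generators, act on the second factor. The sign function satisfies $\sigma_nf=(1-1/r)f$ for $n\ge2$. Hence the limit need not be invariant under all elements of even length.

\subsection{Outline of the argument}

By a Markov operator on a standard probability space $(\Omega,m)$ we mean the transition operator of a Markov chain with stationary measure $m$. Call a Markov operator $Q$ \emph{analytic} with constant $A\ge1$ if
\begin{equation}\label{eq:analytic}
\sum_{n\ge0}(n+1)\|Q^n(I-Q)f\|_2^2\le A^2\|f\|_2^2\qquad(f\in L^2).
\end{equation}
For example, the square of a self-adjoint Markov operator is analytic, by the spectral theorem. For an integer $K\ge1$, call a set $D$ of positive integers \emph{$K$-separated} if $n'-n\ge2^{-K}n'$ whenever $n<n'$ belong to $D$. The analytic core of the paper is the next theorem, which also improves the Rota--Stein theorem.

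\begin{thm}\label{thm:op}
Let $Q$ be analytic with constant $A$. There is $C=C(A)$ such that the following hold for all $\lambda>0$.
\begin{enumerate}
\item If $f\in L\log\log L$, then $Q^nf$ converges almost everywhere, and
$$\lambda\, m\Big\{\sup_{n\ge0}|Q^nf|>\lambda\Big\}\le C+C\int\Phi(|f|)\,dm .$$
\item If $D$ is $K$-separated, then $\lambda\, m\{\sup_{n\in D}|Q^nf|>\lambda\}\le CK\|f\|_1$. Consequently $Q^nf$ converges almost everywhere along every lacunary sequence, for all $f\in L^1$.
\end{enumerate}
\end{thm}

The double logarithm arises as follows. For a function of height $2^H$, polynomial interpolation reduces the supremum over all times to a supremum over a set with about $H^2$ points in each dyadic interval. By (2), such a set costs only $\log H$.

Section \ref{sec:op} proves Theorem \ref{thm:op}. In \S\ref{sec:main} we show that the $d$-th power of the Markov operator of a centered chain is analytic, and deduce Theorem \ref{thm:main}. The counterexample is built in \S\ref{sec:sharp}, and hyperbolic groups are treated in \S\ref{sec:hyp}. The letters $c,C$ denote positive constants that may change from line to line.

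\section{Proof of Theorem \ref{thm:op}}\label{sec:op}

In this section constants depend only on $A$, and unmarked norms are $L^2$ norms. The sequence $\|Q^n(I-Q)f\|$ is nonincreasing, so \eqref{eq:analytic} gives $\|Q^n(I-Q)\|\le2A/(n+1)$. Applying this $i$ times with $\lfloor n/i\rfloor$ in place of $n$, we get
\begin{equation}\label{eq:ritt}
\|Q^n(I-Q)^i\|\le\Big(\frac{2Ai}{n+1}\Big)^i\qquad(i\ge1).
\end{equation}

We begin with an energy estimate. It is important that its main term involves only the smaller of the two sets.

\begin{lem}\label{lem:energy}
Let $F$ be the disjoint union of measurable sets $F_n$, $n\in\Z$, all but finitely many of them empty. Let $B\subset F$ and $B_n=B\cap F_n$. For $k\ge0$ put
$$W_k=\sum_n\ \sum_{2^k\le s<2^{k+1}}\langle Q^s\one_{B_n},\one_{F_{n+s}}\rangle .$$
Then, for every finite set $\cK$ of nonnegative integers,
$$\sum_{k\in\cK}W_k\le C|\cK|\,m(B)+C|\cK|^{3/4}\,m(F).$$
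\end{lem}

\begin{proof}
Assume $m(B)>0$. Fix $k$, and let $\tau=2^k$ and $h=\lfloor\tau/2\rfloor$. Fix a smooth function $0\le\eta\le1$ supported in $[3/4,3]$ and equal to $1$ on $[1,2]$. For $|\theta|\le\pi$ define
$$T_\theta=\sum_s\eta(s/\tau)e^{is\theta}Q^{s-h},\qquad \phi_\theta=\sum_ne^{in\theta}\one_{B_n},\qquad \psi_\theta=\sum_ne^{in\theta}\one_{F_n}.$$
Then $|\phi_\theta|=\one_B$ and $|\psi_\theta|=\one_F$. By positivity of $Q$ and orthogonality of the exponentials,
\begin{equation}\label{eq:fourier}
W_k\le\frac1{2\pi}\int_{-\pi}^{\pi}\langle T_\theta Q^h\phi_\theta,\psi_\theta\rangle\,d\theta .
\end{equation}
By \eqref{eq:ritt}, the second differences of $s\mapsto\eta(s/\tau)Q^{s-h}$ have norm at most $C\tau^{-2}$. Two summations by parts, together with the bound $\|T_\theta\|\le3\tau$, give
\begin{equation}\label{eq:T}
\|T_\theta\|\le C\tau(1+\tau|\theta|)^{-2}.
\end{equation}

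We now introduce a weight which almost commutes with $T_\theta$. Put
$$u=Q^h\one_B,\qquad \beta=m(B)/m(F),\qquad w=(u+\beta)^{1/2},\qquad z_\theta=w^{-1}Q^h\phi_\theta .$$
Since $|Q^h\phi_\theta|\le u\le1$, we have
$$\|z_\theta\|^2\le m(B),\qquad\|w\psi_\theta\|^2\le2m(B),\qquad\|w\|_\infty^2\le2.$$
The integrand in \eqref{eq:fourier} equals
$$\langle T_\theta z_\theta,w\psi_\theta\rangle+\langle(T_\theta w-wT_\theta)z_\theta,\psi_\theta\rangle .$$
By \eqref{eq:T}, the first term contributes at most $Cm(B)$ to the integral, and the second has modulus at most $C\tau(1+\tau|\theta|)^{-2}m(F)$.

We bound the second term in another way as well. Let $(Y_j)$ be the stationary chain with transition operator $Q$, and put
$$\eps_k^2=\max_{0\le j\le3\tau}\E|u(Y_j)-u(Y_0)|^2.$$
The function $t\mapsto(t+\beta)^{1/2}$ has Lipschitz constant $1/(2\sqrt\beta)$ on $[0,\infty)$. Therefore, for $0\le j\le3\tau$,
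\begin{align*}
|\langle(Q^jw-wQ^j)z_\theta,\psi_\theta\rangle|
&\le\E\big[\,|w(Y_j)-w(Y_0)|\,|z_\theta(Y_j)|\,\big]\\
&\le\frac{\eps_k\,m(B)^{1/2}}{2\sqrt\beta}=\frac{\eps_k\,m(F)^{1/2}}2 .
\end{align*}
So the second term also has modulus at most $C\tau\eps_km(F)^{1/2}$. Since $\int_\R\min(ay^{-2},b)\,dy=4\sqrt{ab}$, the two bounds together yield
\begin{equation}\label{eq:Wk}
W_k\le Cm(B)+C\eps_k^{1/2}m(F)^{3/4}.
\end{equation}

It remains to sum the errors. We have
$$\E|u(Y_j)-u(Y_0)|^2=\|u\|^2-\|Q^ju\|^2+\|u-Q^ju\|^2,$$
and $3\tau\le6(h+1)$. Hence
$$\eps_k^2\le\|Q^h\one_B\|^2-\|Q^{4\tau}\one_B\|^2+6\sum_{h\le n<4\tau}(n+1)\|Q^n(I-Q)\one_B\|^2 .$$
As $k$ varies, the intervals $[h,4\tau)$ cover each integer at most three times. Telescoping and \eqref{eq:analytic} give $\sum_k\eps_k^2\le Cm(B)\le Cm(F)$. Now sum \eqref{eq:Wk} over $\cK$ and apply H\"older's inequality.
\end{proof}

\begin{prop}\label{prop:trim}
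Let $D$ be a finite $K$-separated set and let $f\ge0$ be integrable. Every measurable set $F$ has a subset $F'$ such that
$$m(F\setminus F')\le K^{-1/4}m(F),\qquad\int_{F'}\max_{n\in D}Q^nf\,dm\le CK\|f\|_1 .$$
\end{prop}

\begin{proof}
Partition $F$ into sets $F_n$, $n\in D$, so that the maximum equals $Q^nf$ on $F_n$. Put $F_n=\emptyset$ for $n\notin D$. Define the \emph{potential} $U$ on $F$ by
$$U=\sum_{n'\ge n}(Q^*)^{n'-n}\one_{F_{n'}}\quad\text{on }F_n .$$
We claim that, for every $B\subset F$,
\begin{equation}\label{eq:pot}
\int_BU\,dm=\sum_{n\le n'}\langle Q^{n'-n}\one_{B_n},\one_{F_{n'}}\rangle\le C_1Km(B)+C_1K^{3/4}m(F).
\end{equation}
The pairs with $n=n'$ contribute $m(B)$. Let $I_j=[2^{jK},2^{(j+1)K})$ for $j\ge0$. Call a pair $n<n'$ in $D$ \emph{near} if $n\in I_j$ and $n'\in I_j\cup I_{j+1}$ for some $j$, and \emph{far} otherwise.

For a near pair with $n\in I_j$, separation gives $2^{(j-1)K}\le n'-n<2^{(j+2)K}$. Apply Lemma \ref{lem:energy}, with $|\cK|\le3K$, to the sets $\bigcup_{n\in I_j}B_n\subset\bigcup_{n\in I_j\cup I_{j+1}}F_n$, and sum over $j$. This bounds the contribution of the near pairs as required.

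A far pair has $n'\ge2^Kn$, so $\|Q^{n'-n}-Q^{n'}\|\le Cn/n'$ by \eqref{eq:ritt}. The far pairs therefore contribute at most
$$\sum_{n'}\langle Q^{n'}\one_B,\one_{F_{n'}}\rangle+C\sum_{\substack{n,n'\in D\\ n'\ge2^Kn}}\frac n{n'}\,m(F_n)^{1/2}m(F_{n'})^{1/2}.$$
The first sum is at most $m(F)$, because $Q^{n'}\one_B\le1$. Each interval $[2^i,2^{i+1})$ contains at most $2^K$ points of $D$, so the matrix $(n/n')$ in the second sum has row and column sums at most $4$. By Schur's test that sum is at most $4m(F)$. This proves \eqref{eq:pot}.

Take $B=\{x\in F:U(x)>2C_1K\}$ and $F'=F\setminus B$. Then \eqref{eq:pot} gives $m(B)\le K^{-1/4}m(F)$. Put $F_n'=F'\cap F_n$ and
$$g_n=\sum_{n'\ge n}(Q^*)^{n'-n}\one_{F'_{n'}}=\one_{F_n'}+Q^*g_{n+1}.$$
On $F_n'$ we have $g_n\le U\le2C_1K$, and elsewhere $g_n=Q^*g_{n+1}$. By downward induction, $g_n\le2C_1K$ almost everywhere for every $n$. Thus
\[\int_{F'}\max_{n\in D}Q^nf\,dm=\langle f,g_0\rangle\le2C_1K\|f\|_1 .\qedhere\]
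\end{proof}

Let $D_K=\{a2^b:1\le a<2^K,\ b\ge0\}$. In $[2^j,2^{j+1}]$ this set is an arithmetic progression with step $\max(1,2^{j+1-K})$, so it is $K$-separated. Fix $K_0=K_0(A)$ with $2^{K_0-1}\ge24A$.

\begin{lem}\label{lem:interp}
Let $H\ge1$ and $K$ be integers with $2^K\ge2^{K_0+1}H^2$. For every real $f\in L^2$ there is a function $R\ge0$ with $\|R\|\le C2^{-H}\|f\|$ such that
$$|Q^nf|\le2\max_{n'\in D_K,\ n'\le2n}|Q^{n'}f|+R\qquad\text{for all }n\ge1 .$$
\end{lem}

\begin{proof}
The integers $1\le n\le2^{K_0}$ belong to $D_K$. Consider consecutive points $a<a+\ell$ of $D_{K_0}$ with $a\ge2^{K_0}$. Then $a$ is even and $\ell\le a/(24A)$. For integers $0\le j\le\ell$,
$$Q^{a+j}f=\sum_{i\ge0}\binom ji\,Q^a(Q-I)^if .$$
At each point of $\Omega$, the terms with $i\le H$ form a polynomial $p(j)$ of degree at most $H$. The remaining terms are bounded by
$$R_a=\sum_{i>H}\binom\ell i\,|Q^a(I-Q)^if| .$$
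By \eqref{eq:ritt} and the inequality $(i-1)^{i-1}\le3^{i-1}i!$,
\begin{align*}
\binom\ell i\|Q^a(I-Q)^if\|&\le\frac{\ell^i}{i!}\Big(\frac{4A(i-1)}a\Big)^{i-1}\|Q^{a/2}(I-Q)f\|\\
&\le2^{1-i}\,\ell\,\|Q^{a/2}(I-Q)f\| .
\end{align*}
Each dyadic interval contains $2^{K_0-1}$ values of $a$. Using the monotonicity of $\|Q^n(I-Q)f\|$ and \eqref{eq:analytic}, we obtain
$$\sum_a\|R_a\|^2\le C4^{-H}\sum_{j\ge K_0}4^j\|Q^{2^{j-1}}(I-Q)f\|^2\le C4^{-H}\|f\|^2 .$$

The set $D_K\cap[a,a+\ell]$ is a progression that contains both endpoints. If its step is $1$, there is nothing to prove on this interval. Otherwise its step is $2^{K_0-K}\ell\le\ell/(2H^2)$. Markov's inequality for polynomials states that $\max_{[0,\ell]}|p'|\le2H^2\ell^{-1}\max_{[0,\ell]}|p|$. It follows that $\max_{[0,\ell]}|p|$ is at most twice the maximum of $|p(j)|$ over those $j\in[0,\ell]$ with $a+j\in D_K$. Hence the lemma holds with $R=3\sup_aR_a$.
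\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:op}]
For the two inequalities we may assume $f\ge0$. For (2), we may take $D$ finite. Apply Proposition \ref{prop:trim}, with $16K$ in place of $K$, to $F=\{\max_{n\in D}Q^nf>\lambda\}$. Then $\lambda m(F)/2\le CK\|f\|_1$.

For (1), put $H_l=2^{2^l}$ and $K_l=2^{l+2}$, so that $2^{K_l}=H_l^4$. Choose $l_0$ with $H_{l_0}^2\ge2^{K_0+1}$ and $\sum_{l\ge l_0}K_l^{-1/4}\le1/2$. Write $f=\sum_{l\ge l_0}f_l$, where $f_{l_0}$ is the restriction of $f$ to $\{f\le2^{H_{l_0}/2}\}$, and $f_l$ for $l>l_0$ is its restriction to $\{2^{H_{l-1}/2}<f\le2^{H_l/2}\}$. Then
$$\sum_lK_l\|f_l\|_1\le C\int\Phi(f)\,dm .$$
Lemma \ref{lem:interp}, applied to $f_l,H_l,K_l$, gives remainders $R_l$ with $\|R_l\|_1\le C2^{-H_l/2}$.

Fix $N$ and let $F=\{\max_{1\le n\le N}Q^nf>\lambda\}$. For each $l$, apply Proposition \ref{prop:trim} to $F$, $f_l$ and $D_{K_l}\cap[1,2N]$. The intersection $F'$ of the resulting subsets has measure at least $m(F)/2$. Therefore
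$$\frac\lambda2m(F)\le\sum_l\int_{F'}\max_{1\le n\le N}Q^nf_l\,dm\le\sum_l\big(CK_l\|f_l\|_1+\|R_l\|_1\big)\le C+C\int\Phi(f)\,dm .$$
Let $N\to\infty$. The term $n=0$ is handled by Chebyshev's inequality.

The functions $f'=g+(I-Q)h$, with $g,h\in L^2$ and $Qg=g$, are dense in $L^2$. For them $Q^nf'\to g$ almost everywhere, by \eqref{eq:analytic}. Given a real $f\in L\log\log L$ and $\eps>0$, truncation and approximation in $L^2$ produce such an $f'$ with $\int\Phi(|f-f'|/\eps)\le1$. Apply the maximal inequality to $(f-f')/\eps$ with $\lambda=\eps^{-1/2}$. It shows that $\limsup Q^nf-\liminf Q^nf\le2\sqrt\eps$ outside a set of measure $C\sqrt\eps$. This proves convergence in (1). A lacunary sequence is $K$-separated for some $K$, so the same argument proves convergence in (2).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The two lemmas of this section do not assume $\Gamma_o=\Gamma$, and it suffices to work with real functions. Define a Markov operator on $(V\times X,\nu\times\mu)$ by
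$$P\varphi(v,x)=\sum_{a^-=v}\Pi_a\,\varphi(a^+,x\cL(a)).$$
Viewing $f$ as a function on $V\times X$, we have $S_nf=\sum_v\nu(v)(P^nf)(v,\cdot)$.

Let $\tilde G$ be the graph on $V\times\Gamma$ in which each $a\in E$ lifts to the edges $(a^-,g)\to(a^+,g\cL(a))$. The group $\Gamma$ acts on $\tilde G$ from the left, and relations lift to closed walks. For $y=(v,g)$ define $\varphi_y\in L^2(X)$ by $\varphi_y(x)=\varphi(v,xg)$. The inner products $\langle\varphi_y,\psi_{y'}\rangle$ are unchanged when $y$ and $y'$ are translated by the same element of $\Gamma$.

When $d>0$, put $Q=P^d$ and $\cE(\varphi)=\langle(I-Q)\varphi,\varphi\rangle$. Let $\Lambda_v$ be the group of labels of closed walks at $v$ whose signed length is divisible by $d$. Its index in $\Gamma_v$ is at most $d$.

\begin{lem}\label{lem:sync}
Suppose $d>0$. There are $M$ and $C$ such that, for all $\varphi\in L^2$,
\begin{equation}\label{eq:sync}
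\cE(\varphi)\le C\big(\|\varphi\|^2-\|Q^M\varphi\|^2\big).
\end{equation}
For every $\varphi\in L^1$, the sequence $Q^n\varphi$ converges in $L^1$ to a function $\varphi^\infty$, and $\varphi^\infty(v,\cdot)$ is $\Lambda_v$-invariant for each $v$.
\end{lem}

\begin{proof}
Call two vertices of $\tilde G$ \emph{siblings} if they are the ends of directed paths with the same origin and the same length. Let $[y]$ be the class of $y$ in the equivalence relation generated by siblings. Successors of siblings are siblings. So there is a well-defined map $\mathsf s$ on classes with $\mathsf s[y]=[y']$ for every edge $y\to y'$.

By induction on the number of edges, a walk of signed length $j$ from $y$ to $y'$ gives $\mathsf s^{n+j}[y]=\mathsf s^n[y']$ for all large $n$. Relations can be conjugated, reversed and concatenated, so every vertex of $G$ carries a relation of signed length $d$. Hence $\mathsf s^{n+d}=\mathsf s^n$ for some $n$; one $n$ serves for all classes because $V$ is finite. Every vertex has a predecessor, so $\mathsf s$ is onto, and thus $\mathsf s^d$ is the identity. We conclude that \emph{the ends of a walk of signed length divisible by $d$ are equivalent}.

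For a path $p$ in $G$, write $y(p)=(p^+,\cL(p))$. The formula for a variance gives
$$\cD_n(\varphi):=\|\varphi\|^2-\|P^n\varphi\|^2=\frac12\sum_v\nu(v)\sum_{p,p'}\Pi_p\Pi_{p'}\|\varphi_{y(p)}-\varphi_{y(p')}\|^2,$$
where $p,p'$ run over the paths of length $n$ from $v$. This quantity is nondecreasing in $n$. By the triangle inequality, for each pair $y,y'$ of equivalent vertices there are $n$ and $C$ with $\|\varphi_y-\varphi_{y'}\|^2\le C\cD_n(\varphi)$. Now
$$\cE(\varphi)=\frac12\sum_{|p|=d}\nu(p^-)\Pi_p\,\|\varphi_{(p^-,e)}-\varphi_{y(p)}\|^2$$
is a finite sum over pairs of equivalent vertices. This proves \eqref{eq:sync}.

Since $\|(I-Q)\varphi\|^2\le2\cE(\varphi)$ and $\|Q^n\varphi\|$ converges, \eqref{eq:sync} shows that $Q^n(I-Q)\varphi\to0$ in $L^2$. The space $L^2$ is the sum of the kernel and the closed range of $I-Q$, so $Q^n\varphi$ converges to a $Q$-invariant function. If $Q\varphi=\varphi$, then $\cD_n(\varphi)=0$ for every $n$. Thus $\varphi_y$ depends only on $[y]$, which gives the invariance under $\Lambda_v$. The statements for $L^1$ follow by density.
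\end{proof}

\begin{lem}\label{lem:sector}
If the chain is centered, then $Q=P^d$ is analytic.
\end{lem}

\begin{proof}
We first prove the sector condition
\begin{equation}\label{eq:sector}
|\langle(I-Q)\varphi,\psi\rangle|\le C\,\cE(\varphi)^{1/2}\cE(\psi)^{1/2}.
\end{equation}
Give $\tilde G\times\Z/d$ the edges $(y,j)\to(y',j+1)$, where $y\to y'$. For a vertex $z=(y,j)$ with $1\le j\le d$, put $\varphi_z=(P^{d-j}\varphi)_y$, and define $\psi_z$ in the same way. For each $a\in E$ fix a lift $y\to y'$, and let $\sum_{z\to z'}$ denote the sum over the $d$ edges $(y,j)\to(y',j+1)$. Then
$$\langle(I-Q)\varphi,\psi\rangle=\sum_aJ_a\sum_{z\to z'}\langle\varphi_z-\varphi_{z'},\psi_z\rangle ,$$
because the terms with $j<d$ vanish after summation over $a$. Write the right-hand side as
\begin{equation}\label{eq:split}
\sum_aJ_a\,\omega(a)+\frac12\sum_aJ_a\sum_{z\to z'}\langle\varphi_z-\varphi_{z'},\psi_z-\psi_{z'}\rangle,
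\end{equation}
where $\omega(a)=\frac12\sum_{z\to z'}\langle\varphi_z-\varphi_{z'},\psi_z+\psi_{z'}\rangle$.

When $\psi=\varphi$, the function $\omega$ is a coboundary, so the first sum vanishes and the second equals $\cE(\varphi)$. It follows that $\|\varphi_z-\varphi_{z'}\|\le C\cE(\varphi)^{1/2}$ along every edge, and likewise for $\psi$. In particular the second sum in \eqref{eq:split} satisfies the bound \eqref{eq:sector}.

A relation has signed length divisible by $d$, so it lifts to $d$ closed walks $z_0,z_1,\dots,z_n=z_0$, one for each initial value of $j$. The summands defining $\omega$ change sign when $z$ and $z'$ are exchanged. Hence the signed sum of $\omega$ along the relation is the sum, over these lifts, of
$$\frac12\sum_{i<n}\langle\varphi_{z_i}-\varphi_{z_{i+1}},\ \psi_{z_i}+\psi_{z_{i+1}}-2\psi_{z_0}\rangle .$$
We were free to insert $\psi_{z_0}$ because the walks are closed. This expression is at most $C\cE(\varphi)^{1/2}\cE(\psi)^{1/2}$ in modulus, with $C$ depending on the relation. Since $J$ is a fixed finite combination of flows of relations, \eqref{eq:sector} follows.

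Put $a_n=\|Q^n(I-Q)\varphi\|^2$ and $b_n=\|Q^n\varphi\|^2$. Apply \eqref{eq:sector} and \eqref{eq:sync} to the functions $Q^n\varphi$ and $Q^n(I-Q)\varphi$. This gives
$$a_n\le C(b_n-b_{n+M})^{1/2}(a_n-a_{n+M})^{1/2}.$$
Let $s_N=\sum_{n\le N}(n+1)a_n$. We have $\sum_n(b_n-b_{n+M})\le M\|\varphi\|^2$ and
$$\sum_{n\le N}(n+1)^2(a_n-a_{n+M})\le\sum_{n\le N}\big[(n+1)^2-(n+1-M)_+^2\big]a_n\le2Ms_N .$$
The Cauchy--Schwarz inequality yields $s_N\le CM\|\varphi\|\,s_N^{1/2}$, which proves \eqref{eq:analytic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $d>0$. By Lemma \ref{lem:sync}, $P^{dn+i}f\to P^if^\infty$ in $L^1$, so $S_{dn+i}f$ converges. Also $\frac1d\sum_{i<d}P^{n+i}f$ converges to the $P$-invariant function $\bar f=\frac1d\sum_{i<d}P^if^\infty$.

If $f\in L^2$, then $\langle(I-P)\bar f,\bar f\rangle=0$, so $\bar f_y=\bar f_{y'}$ along every edge of $\tilde G$. This graph is connected, because $\Gamma_o=\Gamma$. Hence $\bar f$ is a $\Gamma$-invariant function of $x$ alone. Since $P$ preserves integrals over $V\times B$ for each invariant set $B$, we get $\bar f=\E[f|\Gamma]$. By density the same holds for $f\in L^1$.

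If the chain is centered and $f\in L\log\log L$, then $Q^nf$ converges almost everywhere, by Lemma \ref{lem:sector} and Theorem \ref{thm:op}. The operators $P^i$ are given by finite sums of translates, so they preserve this convergence. This proves the positive statements.

Suppose $d=0$. Taking $c\equiv1$ in the proof of Proposition \ref{prop:drift}, we find $\chi:\Gamma\to\Z$ with $\chi(\cL(p))=|p|+O(1)$ for all paths $p$. Let $\Gamma$ act on $\R/2\pi\Z$ by $xg=x+\alpha\chi(g)$, and let $f(x)=e^{ix}$. Then $\bar S_{n,k}f=(e^{in\alpha}+O(k\alpha))f$, uniformly in $n$. For given $k$ and small $\alpha>0$, this does not converge.

Finally, suppose that the chain is not centered. We use the sweeping-out mechanism of \cite{BJR}. Choose $\chi:\Gamma\to\Z$ with $\ell=\sum_aJ_a\chi(\cL(a))>0$. For a stationary path $p$ of length $n$, the variable $\chi(\cL(p))$ has mean $\ell n$. Its variance is $O(n)$, as for any additive functional of a finite irreducible chain.

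Let $g\in\Gamma$ act on $X=\prod_j\Z/M_j$ by adding $\chi(g)$ to each coordinate. Let $B$ be the set of $x$ for which some $x_j$ is within $M_j^{2/3}$ of $0$ modulo $M_j$. If the integers $M_j$ grow fast enough, then $\mu(B)\le1/2$. For any $x$ and $j$ there is $n\in[M_j,CM_j]$ such that $x_j+\ell n$ is within $\ell$ of $M_j\Z$. For fixed $k$, Chebyshev's inequality gives $\bar S_{n,k}\one_B(x)\ge1-O(M_j^{-1/3})$. So $\limsup_n\bar S_{n,k}\one_B=1$ everywhere, while $\int\bar S_{n,k}\one_B\,d\mu\le1/2$. Almost everywhere convergence is therefore impossible.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

Let $q+1\ge4$ be the degree of the Cayley tree of $\F$. As in \cite{Orn,Tao}, we store mass in traps which release it after prescribed delays; our traps are a variant of Tao's infinitely large balls. We replace the inductive gluing of those papers by a Cauchy random walk, which makes the estimate quantitative.

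\begin{prop}\label{prop:example}
There is $c>0$ such that, for every large even $N$, there are an action of $\F$ and a function $0\le f_N\le q^N$ with
$$\int f_N\,d\mu\le1,\qquad\mu\Big\{\sup_n\sigma_{2n}f_N\ge c\log N\Big\}\ge c .$$
\end{prop}

\begin{proof}
\emph{The action.} A \emph{depth function} is a map $\delta:\F\to\Z_{\ge0}$ such that each vertex $g$ has exactly one neighbor of depth $\delta(g)+1$, called its \emph{parent}, while its other $q$ neighbors have depth $\max(\delta(g)-1,0)$. An edge is \emph{flat} if both ends have depth $0$. Every other edge joins a vertex to its parent.

Choose $\delta$ at random as follows. Let $\delta(e)=j$ with probability $\pi_j=(q-1)q^{-j-1}$, and choose the parent of $e$ uniformly. Proceed outwards. Each vertex whose parent is not its neighbor in the direction of $e$ chooses a parent uniformly among its $q$ other neighbors.

For a neighbor $s$ of $e$, the law of $(\delta(e),\delta(s))$ is symmetric, because $\pi_j=q\pi_{j+1}$. Given this pair, the same rule is applied on both sides of the edge. Starting the construction at $s$ therefore gives the same law, so the law of $\delta$ is $\F$-invariant.

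Given $\delta$, define $z:\F\to\R/N\Z$. Let $z(e)$ be uniform, let $z$ be constant across non-flat edges, and let its increments across flat edges be independent standard Cauchy variables. The law $\mu$ of $x=(\delta,z)$ is invariant under the action $(xg)(h)=x(gh)$. Identify $\R/N\Z$ with $[0,N)$, and set
$$f_N(x)=q^{\delta(e)}\,\one\{\lfloor z(e)\rfloor=\delta(e)\}.$$
Then $f_N\le q^N$ and $\int f_N\,d\mu=N^{-1}\sum_{j<N}\pi_jq^j\le1$.

\emph{A lower bound for the averages.} Condition on a value $z(e)\in[N/2,N)$ and put $n=\lfloor z(e)\rfloor$. Let $e=g_0,g_1,\dots$ be a uniformly random geodesic ray, independent of $x$. Then $\sigma_nf_N(x)=\E[f_N(xg_n)\mid x]$. For $2\le s\le N/2$, let $\cA_s$ be the event that the first and the $s$-th edges of the ray are flat and $\lfloor z(g_s)\rfloor=n-s$. Put $Z=\sum_s\one_{\cA_s}$.

On $\cA_s$, given $x$ and $g_0,\dots,g_s$, each of the next $n-s$ steps goes to the parent with total probability $q^{-(n-s)}$. If this happens, then $\delta(g_n)=\lfloor z(g_n)\rfloor=n-s$, so $f_N(xg_n)=q^{n-s}$. These outcomes are disjoint for different $s$. Hence
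\begin{equation}\label{eq:lower}
\sigma_nf_N(x)\ge\E[Z\mid x].
\end{equation}

\emph{Moments of $Z$.} The first edge is flat with a fixed positive probability. After a flat edge, the ray climbs $j\ge0$ steps, descends $j$ steps, and crosses another flat edge, with probability $(q-1)q^{-j-1}$. So the flat edges along the ray form an aperiodic renewal process whose gaps have exponential tails.

Start this process with a renewal at time $0$. Let $\mathcal R_s$ be the event of a renewal at time $s$, and let $k_s$ be the number of renewals in $[1,s]$. The renewal theorem gives $\PP(\mathcal R_s)\ge c$ for all $s$, and Chernoff's bound gives $\PP(k_s<cs)\le Ce^{-cs}$. Consequently, for $s\ge1$,
$$\E[k_s;\mathcal R_s]=\sum_{i=1}^s\PP(\mathcal R_i)\PP(\mathcal R_{s-i})\ge cs,\qquad\E[1/k_s;\mathcal R_s]\le C/s .$$
Across $k$ flat edges, $z$ changes by a Cauchy variable of scale $k$, reduced modulo $N$. For $1\le k\le s\le N$, its density is at most $C/k$ everywhere, and at least $ck/s^2$ within distance $s+1$ of $0$. It follows that
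$$\frac cs\le\PP(\cA_s)\le\frac Cs,\qquad\PP(\cA_s\cap\cA_{s'})\le\frac C{s(s'-s)}\quad(s<s').$$
Thus $\E Z\ge c\log N$ and $\E Z^2\le C\log^2N$. By Jensen's inequality, $\E[Z\mid x]$ satisfies the same two bounds. The Paley--Zygmund inequality and \eqref{eq:lower} show that $\sigma_nf_N\ge c\log N$ with conditional probability at least $c$. To finish, integrate over those $z(e)\in[N/2,N)$ for which $n$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By the hypothesis on $\Psi$, there are large even integers $N_j$ with $1+\Psi(q^{N_j})\le j^{-3}\log N_j$. Take the product of the corresponding actions, and put
$$f=\sup_j\frac j{\log N_j}\,f_{N_j},$$
where $f_{N_j}$ depends on the $j$-th coordinate. The functions under the supremum have summable integrals, so the supremum is attained almost everywhere. The $j$-th of them is at most $q^{N_j}$. Therefore
$$\int f\,(1+\Psi(f))\,d\mu\le\sum_j\frac{j\,(1+\Psi(q^{N_j}))}{\log N_j}\le\sum_jj^{-2}<\infty .$$
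The events $\{\sup_n\sigma_{2n}f_{N_j}\ge c\log N_j\}$ are independent and have probability at least $c$. Almost every point lies in infinitely many of them, and on the $j$-th one $\sup_n\sigma_{2n}f\ge cj$.
\end{proof}

\section{Proof of Theorem \ref{thm:hyp}}\label{sec:hyp}

We use three facts about a non-elementary hyperbolic group with a word metric.
\begin{itemize}
\item There is a finite directed graph, with edges labeled by generators and all vertices accessible from an initial vertex $*$, such that $\cL$ maps the paths of length $n$ from $*$ bijectively onto $\Sigma_n$ (Cannon; see \cite[Chapter 9]{GH}). For $g\in\Sigma_n$, we write $g_j$ for the label of the first $j$ edges of its path.
\item There is $\rho>1$ with $c\rho^n\le|\Sigma_n|\le C\rho^n$ \cite{Coo}.
\item If $H\le\Gamma$ has infinite index, then $|H\cap\Sigma_n|=o(\rho^n)$ \cite[Theorem 4.3]{GMM}.
\end{itemize}

Call a strongly connected component of the graph \emph{maximal} if its adjacency matrix has spectral radius $\rho$. As observed in \cite{CF}, the growth bound prevents a directed path from joining two distinct maximal components. So a path from $*$ that meets a maximal component has a unique decomposition $\alpha\beta\gamma$, where $\beta$ is the part inside the component. There is $\rho_0<\rho$ such that only $O(\rho_0^j)$ pairs $(\alpha,\gamma)$ have $|\alpha|+|\gamma|=j$, and only $O(\rho_0^j)$ paths of length $j$ miss all maximal components.

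On a maximal component, let $\xi>0$ be a right Perron eigenvector. The \emph{Parry chain} is given by $\Pi_a=\xi(a^+)/(\rho\,\xi(a^-))$, so that
\begin{equation}\label{eq:parry}
\Pi_\beta=\rho^{-|\beta|}\,\xi(\beta^+)/\xi(\beta^-).
\end{equation}

\begin{lem}\label{lem:hypcentered}
For each maximal component, $\Gamma_o$ has finite index in $\Gamma$ and the Parry chain is centered.
\end{lem}

\begin{proof}
For all large $n$ in some arithmetic progression, the chain started at $o$ returns to $o$ at time $n$ with probability at least $c$. By \eqref{eq:parry}, there are then at least $c\rho^n$ closed paths of length $n$ at $o$. Their labels are distinct elements of $\Gamma_o\cap\Sigma_n$, because the paths can be appended to a fixed path from $*$ to $o$. Hence $\Gamma_o$ has finite index.

Let $\chi:\Gamma_o\to\Z$ be a homomorphism and put $\ell=\sum_aJ_a\chi(\cL_o(a))$. By Proposition \ref{prop:drift}, it suffices to show that $\ell=0$. Extend $\chi$ to $\Gamma$ by $\chi(ht)=\chi(h)$, where $h\in\Gamma_o$ and $t$ runs over representatives of the right cosets, including $e$. For a generator $s$, the increment $\chi(gs)-\chi(g)$ depends only on $s$ and $\Gamma_og$. In particular $\chi$ is Lipschitz.

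Fix $\eps>0$. Call $g\in\Sigma_n$ \emph{regular} if
$$\Big|\chi(g_j)-\frac jn\chi(g)\Big|\le\eps n\qquad(0\le j\le n).$$
We claim that only $o(\rho^n)$ elements of $\Sigma_n$ are irregular. Fix a pair $(\alpha,\gamma)$, in any maximal component, and continue $\alpha$ by the Parry chain of that component. The current vertex and the coset of the current label together form a finite Markov chain, and the increments of $\chi$ form an additive functional of its steps. Thus $\chi(g_j)/j$ converges almost surely, possibly to a random limit. By \eqref{eq:parry}, only $o(\rho^n)$ of the paths $\alpha\beta\gamma$ have irregular labels. The pairs with $|\alpha|+|\gamma|>j$ account for $O((\rho_0/\rho)^j\rho^n)$ paths, so the claim follows.

Let $n$ be large and in the progression above. By the law of large numbers, the set
$$Y_n=\{g\in\Gamma_o\cap\Sigma_n:|\chi(g)-\ell n|\le\eps n\}$$
has at least $c\rho^n$ elements. Fix $g\in Y_n$ and an integer $R\le n$. If $h\in Y_n$ and $|gh^{-1}|<2n-2R$, then geodesics from $e$ to $g^{-1}$ and to $h^{-1}$ stay uniformly close up to time $R$. So $h^{-1}$ lies in a ball of radius $n-R+O(1)$ determined by $g$, and there are at most $C\rho^{n-R}$ such $h$.

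Fix $R$ large, independently of $n$. Then at least half of the pairs $(g,h)\in Y_n^2$ have a quotient $w=gh^{-1}$ with $2n-2R\le|w|\le2n$. For such a pair, thinness of the triangle $e,g,w$ shows that $g$ is at bounded distance from $w_n$. Hence each $w$ comes from boundedly many pairs, and we obtain at least $c\rho^{2n}$ different elements $w$. For large $n$ one of them is regular.

Since $\chi$ is a homomorphism on $\Gamma_o$, we have $|\chi(w)|\le2\eps n$. Regularity then gives $|\chi(w_n)|\le4\eps n$. On the other hand,
$$|\chi(w_n)-\ell n|\le|\chi(g)-\ell n|+O(1)\le\eps n+O(1).$$
Therefore $|\ell|\le5\eps$. As $\eps$ was arbitrary, $\ell=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
Let $d$ be a common multiple of the periods of the Parry chains, which are positive by Lemma \ref{lem:hypcentered} and Proposition \ref{prop:drift}. The groups $\Lambda_v$ of \S\ref{sec:main}, for $v$ in the maximal components, have finite index in $\Gamma$. Let $\Lambda$ be a normal subgroup of finite index contained in all of them.

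For a pair $(\alpha,\gamma)$, put $j=|\alpha|+|\gamma|$, let $P$ be the operator of its component, and define
$$\varphi_\gamma(v,x)=\frac{\one\{v=\gamma^-\}}{\xi(v)}f(x\cL(\gamma)),\qquad F_n^{\alpha\gamma}(x)=\xi(\alpha^+)\,(P^n\varphi_\gamma)(\alpha^+,x\cL(\alpha)).$$
By \eqref{eq:parry},
\begin{equation}\label{eq:decomp}
\rho^{-n}\sum_{g\in\Sigma_n}f(xg)=\sum_{(\alpha,\gamma):\ j\le n}\rho^{-j}F^{\alpha\gamma}_{n-j}(x)+r_n(x),
\end{equation}
where $\|r_n\|_1\le C(\rho_0/\rho)^n\|f\|_1$. In particular $r_n\to0$ in $L^1$ and almost everywhere.

Let $n\to\infty$ in a fixed residue class modulo $d$. By Lemma \ref{lem:sync}, each $F^{\alpha\gamma}_{n-j}$ converges in $L^1$. Its limit is $\Lambda$-invariant, since $\Lambda$ is normal. We have $\|F_n^{\alpha\gamma}\|_1\le C\|f\|_1$ and $\sum_{(\alpha,\gamma)}\rho^{-j}<\infty$, so \eqref{eq:decomp} converges in $L^1$ to a $\Lambda$-invariant function.

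Now let $f\in L\log\log L$. Apply Lemma \ref{lem:sector} and Theorem \ref{thm:op} to the functions $P^i\varphi_\gamma$, $0\le i<d$. They show that each $F^{\alpha\gamma}_{n-j}$ converges almost everywhere along the residue class. They also show that $M_{\alpha\gamma}=\sup_n|F_n^{\alpha\gamma}|$ satisfies $\mu\{M_{\alpha\gamma}>\lambda\}\le C_f/\lambda$, with $C_f$ independent of the pair. Hence
$$\sum_{(\alpha,\gamma)}\int\min(1,\rho^{-j}M_{\alpha\gamma})\,d\mu\le C_f'\sum_{j\ge0}(1+j)(\rho_0/\rho)^j<\infty .$$
So $\sum\rho^{-j}M_{\alpha\gamma}$ is finite almost everywhere, and \eqref{eq:decomp} converges almost everywhere by dominated convergence for series.

The case $f=1$ shows that $\rho^{-n}|\Sigma_n|$ has a limit in each residue class, and this limit is positive by the growth bound. Thus $\sigma_{dn+i}f$ converges, in the stated senses, to a $\Lambda$-invariant function $L_if$. Taking $X=\Gamma/\Lambda$, we see that the image in $\Gamma/\Lambda$ of the uniform measure on $\Sigma_{dn+i}$ converges to a probability measure $\kappa_i$. Finally, $\E[\,\cdot\,|\Lambda]$ commutes with the action of $\Gamma$, so
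\[L_if=\E[L_if|\Lambda]=L_i\,\E[f|\Lambda]=\sum_{g\in\Gamma/\Lambda}\kappa_i(g)\,\E[f|\Lambda](\,\cdot\,g).\qedhere\]
\end{proof}

\end{document}
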